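\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\bullet}}
\newcommand{\dia}{{\diamond}}
\newcommand{\lto}{\rightsquigarrow}

\title{Space complexity and distortion in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every non-elementary hyperbolic group $H$ and every superadditive space function $f$ of a Turing machine, we embed $H$ in a hyperbolic group with distortion $\exp f$. We also characterize the logarithms of the distortion functions of all finitely generated subgroups of hyperbolic groups. As consequences, we determine exactly which of the functions $\exp^k(n^\alpha)$ occur, and we obtain a hyperbolic group with a rank-$2$ free subgroup whose membership problem is undecidable.
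\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Our results}\label{sec:results}

Mitra (Mj) asked in \cite{Mitra} whether, for each increasing function $f$, some hyperbolic group has a hyperbolic subgroup with distortion of order $\exp f(n)$. There are only countably many such pairs of groups, so the real problem is to say which $f$ occur. Dani and Riley \cite{DR1} realized the distortion functions $\exp^k(n^{p/q})$ for all integers $p>q>0$ and $k>0$, where $\exp^k$ is the $k$-fold iterate of $\exp$. We show here that the answer is governed by the amount of memory needed to compute $f$.

Functions on $\N$ will be non-decreasing throughout. The relations $\preceq$ and $\simeq$ are recalled in Section~\ref{sec:prelim}. The \emph{space function} $S_M$ of a deterministic Turing machine $M$ sends $n$ to the largest number of tape cells that $M$ visits on an accepted input of length at most $n$, or to $n$ if that is larger. The machine need not halt on other inputs, so $S_M$ need not be recursive. Call $f$ \emph{tame} if there is an integer $C$ such that $f(n)\ge n$ and $2f(n)\le f(Cn+C)$ for all $n$. Superadditive functions with $f(n)\geq n$ are tame.

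\begin{mainthm}\label{thm:A}
Let $H$ be a non-elementary hyperbolic group and let $f$ be $\simeq$-equivalent to a space function. Then $H$ is a subgroup of a hyperbolic group $G$ such that $\log\Dist_H^G\simeq f$. If $f$ is tame, then
$$\Dist_H^G \ \simeq \ \exp f.$$
When $H$ is free of rank $2$, we can take $G$ to have a $C'(1/6)$ presentation.
\end{mainthm}

The theorem applies whenever $f(n)\ge n$ and $f(n)$ can be computed in space $O(f(n))$. For example, $\exp(n\log n)$, $\exp(n^{\sqrt2})$ and $\exp^5(n^\pi)$ are distortion functions of free subgroups of hyperbolic groups.

To obtain a converse we use a slightly more general model of computation. A \emph{derivation system} $\D$ consists of a finite alphabet $\Sigma$ and a set of \emph{rules} $u\Leftarrow v,w$. Here $u,v,w\in\Sigma^*$, and $u$ is not the empty word $\eps$. We require that some deterministic Turing machine decides in linear space whether a given triple is a rule. A \emph{derivation} of $u$ is a finite rooted ordered binary tree labelled by words, in which the root is labelled $u$, the leaves are labelled $\eps$, and each non-leaf vertex forms a rule with its two children. Its \emph{width} is the length of its longest label, and its \emph{cost} is the larger of its height and its width. For a derivable word $u$, let $\cost(u)$ be the least cost of a derivation. The \emph{cost function} of $\D$ is
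$$f_\D(n) \ = \ \max\big(\{n\}\cup\{\cost(u) \mid u \text{ is derivable and } |u|\le n\}\big).$$
We say $\D$ is \emph{unambiguous} if no word has two different derivations. This model is a variant of the alternating machines and circuits studied by Ruzzo \cite{Ruzzo} and Venkateswaran \cite{Ven}.

\begin{mainthm}\label{thm:B}
For a function $f$ with $f(n)\ge n$, the following are equivalent.
\begin{enumerate}
\item $f\simeq\log\Dist_H^G$ for some finitely generated subgroup $H$ of a hyperbolic group $G$.
\item $f$ is $\simeq$-equivalent to the cost function of a derivation system.
\end{enumerate}
If $f$ is tame, then they are also equivalent to:
\begin{enumerate}
\item[3.] $\exp f\simeq\Dist_H^G$ for some finitely generated subgroup $H$ of a hyperbolic group $G$.
\end{enumerate}
If the system in (2) is unambiguous, then $H$ can be any prescribed non-elementary hyperbolic group.
\end{mainthm}

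Every cost function $f$ satisfies $f\preceq S_M\preceq f^2$ for some $M$ (Lemma~\ref{lem:space}). So Theorem~\ref{thm:A} is sharp up to squaring $f$. In the next two corollaries even this loss disappears. The first applies, for instance, to $f=\exp g$ for every tame $g$.

\begin{maincor}\label{cor:C}
Let $H$ be a non-elementary hyperbolic group and let $f$ be tame with $f^2\preceq f$. The following are equivalent.
\begin{enumerate}
\item Some finitely generated subgroup of a hyperbolic group has distortion $\simeq\exp f$.
\item $H$ embeds in a hyperbolic group with distortion $\simeq \exp f$.
\item $f$ is $\simeq$-equivalent to a space function.
\end{enumerate}
\end{maincor}

\begin{maincor}\label{cor:D}
Let $H$ be a non-elementary hyperbolic group, let $k\ge1$ be an integer, and let $\alpha\ge1$ be real. The following are equivalent.
\begin{enumerate}
\item Some finitely generated subgroup of a hyperbolic group has distortion $\simeq\exp^k(n^\alpha)$.
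\item $H$ embeds in a hyperbolic group with distortion $\simeq\exp^k(n^\alpha)$.
\item There are a constant $C$ and a deterministic Turing machine which, given an integer $j\ge1$, computes a rational number within $1/j$ of $\alpha$ in space at most $\exp^k(Cj)$.
\end{enumerate}
\end{maincor}

\subsubsection*{Background}
A finitely generated subgroup of a hyperbolic group with subexponential distortion is undistorted \cite[Proposition~2.6]{Kap2}, which is why we only consider $f(n)\geq n$. Before \cite{DR1}, the known distortion functions of free subgroups included iterated exponentials \cite{Mitra,BBD} and Ackermann functions \cite{BDR}. Brady, Dison and Riley remarked in \cite{BDR} that they knew of no finitely presented subgroup of a hyperbolic group more distorted than their examples. The Rips construction \cite{Rips} gives non-recursive distortion, but for subgroups that are not finitely presentable.

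The closest earlier result to Theorem~\ref{thm:A} is in a second paper of Dani and Riley \cite{DR2}. Let $T(n)\ge n$ be the time function of a possibly non-deterministic machine, with $T^3$ superadditive. They show that $2^{T(n)^3}$ is the distortion of a finitely generated normal subgroup of a hyperbolic group. They deduce that $2^{n^\beta}$ occurs for suitably computable $\beta\ge3$. Their subgroups are Rips kernels, so are not finitely presentable. Each such $T^3$ is equivalent to a space function (Remark~\ref{rem:time}). So Theorem~\ref{thm:A} realizes the functions $2^{T(n)^3}$ by free subgroups, though not by normal ones, and it also covers the range between $2^n$ and $2^{n^3}$.

Corollary~\ref{cor:D} is modelled on Olshanskii's description \cite{Ol} of the powers $n^\alpha$ that are space functions of finitely presented groups.

\subsubsection*{Application to the membership problem}

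\begin{maincor}\label{cor:E}
Every non-elementary hyperbolic group $H$ embeds in a hyperbolic group $G$ so that the membership problem for $H$ in $G$ is undecidable and $\Dist_H^G$ has no recursive upper bound. When $H$ is free of rank $2$, we can take $G$ to have a $C'(1/6)$ presentation.
\end{maincor}

Kazachkov \cite{Kaz} recently found finitely generated free subgroups with undecidable membership problem in right-angled Artin groups and mapping class groups. He too encodes a machine in an infinite complex with free fundamental group, but his ambient groups are not hyperbolic.

\subsubsection*{Innovations}
From \cite{DR1} we take the idea of a Rips construction with several families of noise letters in which noise can cross a generator in one direction only. We use that construction to run an automaton. In place of an analysis of van Kampen diagrams, we write down a complex that carries the subgroup. Short words for elements of $H$ lift to this complex, in the spirit of McCammond and Wise \cite{MW}. A weighted version of Dehn's algorithm bounds how deep they go. Detecting acceptance by a conjugate of one letter goes back to Boone \cite{Boone}, and encoding computations in subgroups of free groups to Avenhaus and Madlener \cite{AM}.

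\subsubsection*{Next steps}
Our results fall short of a complete answer to Mitra's question in two ways. For hyperbolic $H$, the functions $\log\Dist_H^G$ include the cost functions of unambiguous systems and are among the cost functions of all systems. Outside the ranges of Corollaries~\ref{cor:C} and~\ref{cor:D}, we do not know whether these two classes agree. Also, when $f$ is not tame we prescribe only $\log\Dist_H^G$ up to $\simeq$, and not $\Dist_H^G$ itself.

\subsubsection*{The organization of this article}
Section~\ref{sec:groups} builds groups $H\le G$ from a derivation system and shows that $H$ is free when the system is unambiguous. Sections~\ref{sec:lower} and~\ref{sec:upper} bound the distortion. Section~\ref{sec:converse} goes the other way, from a subgroup to a derivation system. Section~\ref{sec:leverage} deduces the results stated above.

\subsection{Preliminaries}\label{sec:prelim}

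Write $|w|$ for the length of a word $w$, and $|g|_G$ for the word length of $g$ with respect to a fixed finite generating set of $G$. For finitely generated groups $H\le G$,
$$\Dist_H^G(n) \ = \ \max\{\,|h|_H \mid h\in H,\ |h|_G\le n\,\}.$$
We write $f\preceq g$ if there is an integer $C>0$ with $f(n)\le Cg(Cn+C)+Cn+C$ for all $n$, and $f\simeq g$ if also $g\preceq f$. We put $\log x=\log_2\max\{x,1\}$. If $f\simeq g$ then $\log f\simeq\log g$. So neither $\Dist_H^G$ nor its logarithm depends on the generating sets, up to $\simeq$.

\begin{lemma}\label{lem:exp}
If $f$ is tame, $\log D\simeq f$ and $2^n\preceq D$, then $D\simeq\exp f$.
\end{lemma}

\begin{proof}
Since $2^n\preceq D$, we have $n\le\log D(Cn+C)+C$ for some $C$. Also $n\le f(n)$. So the linear terms in $\log D\simeq f$ can be absorbed, and for some integer $K$,
$$\log D(n)\le Kf(Kn+K),\qquad f(n)\le K\log D(Kn+K)+K.$$
Iterating the tameness condition gives $C'$ with $2Kf(n)\le f(C'n+C')$. The first inequality then gives $\log D(n)\le f(C'(Kn+K)+C')$. The second gives $2f(n)\le\log D(K(C'n+C')+K)+1$. Now exponentiate.
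\end{proof}

\subsection{Motivation for our construction}

Suppose that noise can be pushed across the letters of an alphabet $A$ in one direction only. Then the covering space associated to $H$ contains a copy of the rooted tree $A^*$, with a pair of noise loops at each vertex. A loop at depth $m$ represents an element of $H$ of length exponential in $m$. A defining relation $\rho=\text{noise}$ makes $\rho$ label a closed path at many vertices of this tree at once.

We view a vertex $c$ as the memory of an automaton, and we introduce a generator for each state $\theta$. The edge labelled $\theta$ at $c$ will be a loop exactly when the configuration $(c,\theta)$ leads to a derivable word. One family of relations passes the property of being a loop along the steps of the automaton, in both directions. Inference in only one direction comes from the word $\theta_1^2\theta_2^2\theta_0^{-1}$. If $\theta_1$ and $\theta_2$ are loops at $c$, then it forces $\theta_0$ to be one. If instead $\theta_0$ and $\theta_1$ are loops, then it only forces $\theta_2^2$ to close up, which is harmless.

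Each inference multiplies length in $H$ by a constant, and working at depth $m$ costs a factor exponential in $m$. This is why both height and width appear in the cost. Relations in $H$ can arise only when a loop is forced in two ways, which is why unambiguous systems give free subgroups.

\section{Our groups}\label{sec:groups}

\subsection{Normal systems and their automata}

Call a derivation system \emph{normal} if every derivation has height at most its width, and there are derivable words of every length. In a normal system, $\cost(u)$ is the least width of a derivation of $u$, and $f_\D(n)$ is the largest cost of a derivable word of length at most $n$.

\begin{lemma}\label{lem:normal}
For every system $\D$ with alphabet $\Sigma$ there is a normal system $\D'$, on a larger alphabet, with $f_{\D'}\simeq f_\D$. The same words of $\Sigma^*$ are derivable in both. If $\D$ is unambiguous, then so is $\D'$.
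\end{lemma}

\begin{proof}
Take new letters $\mathtt h,\mathtt w,\mathtt z$. Put $[u,k,m]=u\,\mathtt h^k\mathtt w^m$ for $u\in\Sigma^*\smallsetminus\{\eps\}$ and $k,m\ge1$, and put $[\eps,0,0]=\eps$. The rules of $\D'$ are:
\begin{itemize}
\item $[u,k,m]\Leftarrow[v,k_1,m_1],[w,k_2,m_2]$, whenever $u\Leftarrow v,w$ is a rule of $\D$, $k=1+\max\{k_1,k_2\}$ and $m=\max\{|u|,m_1,m_2\}$;
\item $u\Leftarrow[u,k,m],\eps$, for $u\ne\eps$;
\item $\mathtt z^n\Leftarrow\eps,\eps$, for $n\ge1$.
\end{itemize}
By induction on $k$, derivations of $[u,k,m]$ in $\D'$ correspond bijectively to derivations of $u$ in $\D$ of height $k$ and width $m$. Such a derivation of $[u,k,m]$ has height $k$, and its width is between $|u|+k+m$ and $k+2m$. This gives normality and the claims on derivability and unambiguity. It also gives $f_\D\le f_{\D'}\le3f_\D$.
\end{proof}

From here to the end of Section~\ref{sec:upper}, fix a normal system $\D$ with alphabet $\Sigma$ and cost function $f$.

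For us, a \emph{queue automaton} has a finite alphabet $A$, a finite set $\Theta$ of states, and a set $I$ of \emph{instructions} $s=(\theta,a,b,\theta')$, where $\theta,\theta'\in\Theta$, $a\in A$ and $b\in A\cup\{\eps\}$. There is at most one instruction for each pair $(\theta,a)$. A \emph{configuration} is a pair $(c,\theta)\in A^*\times\Theta$. The instruction $s$ gives the \emph{steps}
$$(ac,\theta)\ \to\ (cb,\theta') \qquad (c\in A^*).$$
So at most one step leaves each configuration, and steps never increase length. The \emph{run} from a configuration is the maximal sequence of steps that starts there.

Take new letters $\#$ and $\e$. A \emph{gate word} is a word $u\#v\#w\e$ with $u,v,w\in\Sigma^*$.

\begin{lemma}\label{lem:automaton}
There is a queue automaton with $A\supseteq\Sigma\cup\{\#,\e\}$ and with distinct states $\theta_0,\theta_1,\theta_2,\theta_*$, such that no instruction starts from $\theta_*$ and the following hold for every gate word $c=u\#v\#w\e$.
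\begin{enumerate}
\item The run from $(c,\theta_0)$ ends at $(u\e,\theta_*)$.
\item The run from $(c,\theta_2)$ ends at $(w\e,\theta_*)$.
\item The run from $(c,\theta_1)$ ends at $(v\e,\theta_*)$ if $u\Leftarrow v,w$ is a rule. Otherwise it never enters the state $\theta_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use three sets of states, which have only $\theta_*$ in common. For (1) and (2), one pass through $c$ suffices, copying or deleting each letter.

Part (3) is the standard simulation of a linear bounded automaton. By tape compression, there is a one-tape Turing machine that decides whether $u\Leftarrow v,w$ is a rule without leaving the cells occupied by $c$. We arrange that, when it accepts, it leaves $v$ and $\e$ in their original cells and blanks in all the others. The automaton treats its queue as a circular tape. It begins by reading a letter without writing one, and from then on holds one cell in its state. It therefore sees each pair of adjacent cells as they pass, and can carry out one move of the machine per circuit. If the machine rejects, the automaton stops in a state other than $\theta_*$. If the machine accepts, the automaton continues until the cell it holds is blank, discards that cell, and copies letters until it has copied $\e$. It then makes a last circuit, deleting blanks, and enters $\theta_*$ as it copies $\e$.
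\end{proof}

\subsection{The definition}

Choose a deterministic finite automaton over $A$, and call the state $\tau(c)$ that it reaches on reading $c\in A^*$ the \emph{type} of $c$. Thus $\tau(ca)$ depends only on $\tau(c)$ and $a$. We choose it so that $\tau(c)$ determines whether $c=\eps$, the first letter of $c$, whether $c=\e$, and whether $c$ is a gate word. This is possible because these are regular conditions.

The generators of $G$ are the elements of $A$, $I$ and $\Theta$, together with two \emph{noise letters} $x_\tau$ and $y_\tau$ for each type $\tau$. To each $c\in A^*$ associate the following words, in which $s=(\theta,a,b,\theta')$ ranges over $I$ and $a'$ ranges over $A$.
\begin{itemize}
\item[(R1)] $a'\,x_{\tau(ca')}\,a'^{-1}$ and $a'\,y_{\tau(ca')}\,a'^{-1}$.
\item[(R2)] $as$, if $c=\eps$; and $a'sa'^{-1}s^{-1}$, if $c$ begins with $a$.
\item[(R3)] $\theta\,bs\,\theta'^{-1}s^{-1}b^{-1}$, if $c$ begins with $a$.
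\item[(R4)] $\theta_*$, if $c=\e$.
\item[(R5)] $\theta_1^2\theta_2^2\theta_0^{-1}$, if $c$ is a gate word.
\end{itemize}
This set of words depends only on $\tau=\tau(c)$, and we denote it by $U_\tau$. Its elements are reduced, have length between $1$ and $6$, and neither begin nor end with a noise letter.

Number the pairs $(\tau,\rho)$ with $\rho\in U_\tau$ by $i=1,\dots,R$. For a large integer $J$, give the $i$th pair the Rips word
$$N_{\tau,\rho} \ = \ x_\tau y_\tau^{iJ+1}\,x_\tau y_\tau^{iJ+2}\cdots x_\tau y_\tau^{iJ+J}.$$
Define $G$ by the relators $\rho N_{\tau,\rho}^{-1}$, and put
$$H \ = \ \langle x,y\rangle, \qquad\text{where } x=x_{\tau(\eps)} \text{ and } y=y_{\tau(\eps)}.$$

The relators are cyclically reduced and have length at least $J^2$. A word $(x_\tau y_\tau^jx_\tau)^{\pm1}$ occurs at most once among the cyclic relators and their inverses, so it is not contained in a piece. Hence a piece consists of at most $6$ letters from some $\rho^{\pm1}$ and at most two subwords of $N_{\tau,\rho}^{\pm1}$, each with at most one letter $x_\tau^{\pm1}$. So pieces have length at most $4(R+1)J+8$. Fix $J\ge6$ so large that the presentation satisfies $C'(1/20)$. Then $G$ is hyperbolic.

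\subsection{The complexes $Y_m$}

Let $m\in\N\cup\{\infty\}$. A configuration is \emph{$m$-true} if its run ends at $(u\e,\theta_*)$ for some $u\in\Sigma^*$ that has a derivation of width at most $m$. Otherwise it is \emph{$m$-false}. We drop the $m$ when it is clear. Three facts follow from Lemma~\ref{lem:automaton}.
\begin{itemize}
\item[(T1)] The two ends of a step are both true or both false.
\item[(T2)] $(\e,\theta_*)$ is true.
\item[(T3)] If $c$ is a gate word with $|c|\le m$, and $(c,\theta_1)$ and $(c,\theta_2)$ are true, then $(c,\theta_0)$ is true.
\end{itemize}

We now build a directed graph labelled by the generators of $G$. Start with a vertex $c$ for each $c\in A^*$. For each configuration, let $z(c,\theta)$ be the vertex $c$ if $(c,\theta)$ is true, and a new vertex if it is false. Add the following edges and paths. The interior vertices of the paths are new.
\begin{itemize}
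\item[(E1)] An edge labelled $a$ from $c$ to $ca$, for all $c\in A^*$ and $a\in A$.
\item[(E2)] Two \emph{noise loops} at each $c\in A^*$, labelled $x_{\tau(c)}$ and $y_{\tau(c)}$.
\item[(E3)] An edge labelled $s$ from $ac$ to $c$, for all $c\in A^*$ and $s=(\theta,a,b,\theta')\in I$.
\item[(E4)] An edge labelled $\theta$ from $c$ to $z(c,\theta)$, for each configuration. When $(c,\theta)$ is true we call this edge a \emph{true loop}.
\item[(E5)] A path labelled $bs$ from $z(ac,\theta)$ to $z(cb,\theta')$, for each step between false configurations, where $s=(\theta,a,b,\theta')$ is its instruction.
\item[(E6)] For each gate word $c$ with $|c|\le m$ such that $(c,\theta_1)$ or $(c,\theta_2)$ is false, one of the following.
\begin{itemize}
\item If $(c,\theta_1)$ is true: an edge labelled $\theta_2$ from $z(c,\theta_2)$ to $z(c,\theta_0)$.
\item If $(c,\theta_1)$ is false and both $(c,\theta_2)$ and $(c,\theta_0)$ are true: an edge labelled $\theta_1$ from $z(c,\theta_1)$ to $c$.
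\item Otherwise: a path labelled $\theta_1\theta_2\theta_2$ from $z(c,\theta_1)$ to $z(c,\theta_0)$.
\end{itemize}
\end{itemize}

\begin{lemma}\label{lem:folded}
This graph is \emph{folded}: no two edges with the same label have the same initial vertex or the same terminal vertex. If $|c|\le m$ and $\rho\in U_{\tau(c)}$, then $\rho$ labels a closed path at $c$.
\end{lemma}

\begin{proof}
The edges (E1)--(E4) form a folded graph. The paths (E5) meet it only at the new vertices $z(c,\theta)$, which so far meet only edges labelled by states. At most one such path leaves each of these vertices. At most one arrives with a given last letter $s$, because a step is determined by its instruction and its target.

Each path (E6) starts at a new vertex, and no other edge labelled by a state leaves that vertex. If the path ends at a new vertex $z(c,\theta_0)$, then its last label is $\theta_2$, whereas the only other edge labelled by a state that arrives there has label $\theta_0$. If the path ends at $c$, then in each of the three cases its last label is a state $\theta$ for which $(c,\theta)$ is false. So no other edge labelled $\theta$ arrives at $c$. Hence the graph is folded.

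The words (R1) and (R2) close up by (E1)--(E3). For (R3), write $c=ac'$. The word $bs$ leads from $ac'$ to $c'b$. It also leads from $z(ac',\theta)$ to $z(c'b,\theta')$, by (T1) in the true case and by (E5) in the false case. So (R3) closes up. Finally, (R4) closes up by (T2), and (R5) by (T3) or (E6).
\end{proof}

For each $c$ with $|c|\le m$ and each $\rho\in U_{\tau(c)}$, attach a $2$-cell along the closed path at $c$ labelled $\rho N_{\tau(c),\rho}^{-1}$. We call it a cell \emph{at $c$}. Let $Y_m$ be the resulting complex, based at $\eps$, and let $Y=Y_\infty$. Reading labels defines a homomorphism $\pi_1(Y_m)\to G$.

\subsection{Consequences of small-cancellation}

We use Greendlinger's Lemma in the following form \cite[Theorem~V.4.4]{LS}. In a $C'(\lambda)$ presentation with $\lambda\le1/6$, every non-empty reduced word that represents $1$ has a subword $\sigma$ such that, for some $\sigma'$ and some relator $r$, the word $\sigma\sigma'$ is a cyclic conjugate of $r^{\pm1}$ and $|\sigma|>(1-3\lambda)|r|$.

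A word is \emph{Dehn-reduced} if it is reduced and has no subword that is more than half of a cyclic conjugate of a relator or its inverse. Geodesic words are Dehn-reduced, and so are reduced words without noise letters. The \emph{weight} of an edge-path in $Y_m$ is the sum of its contributions from noise loops, where each crossing of a noise loop at $c$ contributes $2^{|c|}$.

\begin{lemma}\label{lem:lift}
Let $p$ be an edge-path in $Y_m$ with label $\pi$ and weight at most $2^m$. Let $\omega$ be a Dehn-reduced word with $\pi\omega=1$ in $G$. Then $\omega$ labels a path $q$ starting at the end of $p$, and $pq$ is closed and null-homotopic in $Y_m$.
\end{lemma}

\begin{proof}
We induct on $|\pi|+|\omega|$, the case $0$ being trivial. If $\pi$ is not reduced, then $p$ backtracks, because $Y_m$ is folded. Remove the backtrack and apply induction. If the last letter of $\pi$ cancels the first letter of $\omega$, then delete both, apply induction, and begin $q$ with the reverse of the last edge of $p$.

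Otherwise $\pi\omega$ is reduced. Take $\sigma$, $\sigma'$ and $r=\rho N_{\tau,\rho}^{-1}$ from Greendlinger's Lemma, so that $|\sigma|>0.85|r|$ and $|\sigma'|<0.15|r|$. Write $\sigma=\sigma_1\sigma_2$ with $\sigma_1$ in $\pi$ and $\sigma_2$ in $\omega$. As $\omega$ is Dehn-reduced, $|\sigma_2|\le|r|/2$. So more than $0.35|r|-6$ letters of $\sigma_1$ come from $N_{\tau,\rho}$.

The path $p$ reads one of these letters on a noise loop at a vertex $c$ of type $\tau$. The bound on weight gives $|c|\le m$, so there is a cell at $c$ labelled $r$. Since $Y_m$ is folded, the subpath $p_1$ of $p$ labelled $\sigma_1$ runs along the boundary of this cell. Write that boundary as $p_1p_2p_3$, with labels $\sigma_1$, $\sigma_2$ and $\sigma'$.

Let $p'$ be $p$ with $p_1$ replaced by the reverse of $p_3$, and write $\omega=\sigma_2\omega'$. This $p'$ is a path, because either $\sigma_2$ is empty or $p_1$ is a terminal segment of $p$. All the noise loops on the cell are at $c$, apart from at most one at a vertex $ca'$. As $|r|\ge36$,
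$$\text{weight}(p_3) \ \le \ (0.15|r|+1)\,2^{|c|} \ \le \ (0.35|r|-6)\,2^{|c|} \ \le \ \text{weight}(p_1).$$
So induction applies to $p'$ and $\omega'$ and gives a path $q'$. Let $q=p_2q'$ if $\sigma_2$ is non-empty, and $q=q'$ otherwise. Then $pq$ is homotopic to $p'q'$ across the cell.
\end{proof}

\begin{cor}\label{cor:lift}
\begin{enumerate}
\item The homomorphism $\pi_1(Y)\to G$ is injective.
\item If a Dehn-reduced word represents $h\in H$ and $|h|_H\le2^m$, then it labels a closed path at $\eps$ in $Y_m$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $m=\infty$ and $\omega$ empty. For (2), let $p$ be the path on the noise loops at $\eps$ that spells a shortest word on $x,y$ for $h^{-1}$. Its weight is $|h|_H$.
\end{proof}

\subsection{Freeness}\label{sec:free}

Let $T\subset Y$ consist of the edges (E1), the edges (E4) that are not loops, and all but the last edge of each path (E5) or (E6). Then $T$ is a spanning tree.

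\begin{prop}\label{prop:free}
If $\D$ is unambiguous, then $H$ is free on $x$ and $y$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the set of edges outside $T$, other than the two noise loops at $\eps$. We will match the $2$-cells of $Y$ bijectively with $\mathcal E$, and give $\mathcal E$ a well-founded order. Each cell will cross its own edge exactly once, and every other edge of $\mathcal E$ that it crosses will be earlier. There are five stages, taken in order.

\emph{Stage 1.} Match each (R1)-cell at $c$ with the noise loop at $ca'$ that it crosses. Order these loops by $|c|$.

\emph{Stage 2.} Match the (R2)-cell $as$ at $\eps$ with the $s$-edge leaving $a$. Match the (R2)-cell $a'sa'^{-1}s^{-1}$ at $c$ with the $s$-edge leaving $ca'$. This accounts for each edge (E3) once. Order these edges by the lengths of their initial vertices.

\emph{Stage 3.} The (R3)-cells correspond to the steps of the automaton. Match the cell of a step between false configurations with the last edge of its path (E5).

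\emph{Stage 4.} For each derivable $u$, let $\Gamma_u$ be the graph whose vertices are the configurations with runs ending at $(u\e,\theta_*)$, and whose edges are the steps between them. It is a tree, since the automaton is deterministic. The vertices of the trees $\Gamma_u$ correspond to the true loops, and their edges to the remaining (R3)-cells.

We choose a root in each $\Gamma_u$. The root of $\Gamma_\eps$ is $(\e,\theta_*)$, and we match its loop with the (R4)-cell. An (R5)-cell at $c=u\#v\#w\e$ has both $(c,\theta_1)$ and $(c,\theta_2)$ true exactly when $u\Leftarrow v,w$ is a rule with $v$ and $w$ derivable. By unambiguity, there is exactly one such cell for each derivable $u\ne\eps$, and there is none for other $u$. Let $(c,\theta_0)$ be the root of $\Gamma_u$, and match its loop with that cell. The other true loops on the cell belong to $\Gamma_v$ and $\Gamma_w$.

Match every other vertex of $\Gamma_u$ with the edge that leads from it towards the root. Order the true loops first by the height of the derivation of $u$, and then by distance from the root.

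\emph{Stage 5.} Match each remaining (R5)-cell with the last edge of its path (E6).

Now assign an element of the free group $F(x,y)$ to each edge. The edges of $T$ get $1$, and the noise loops at $\eps$ get $x$ and $y$. By well-founded recursion, give each edge of $\mathcal E$ the unique element that makes the product around its cell trivial. Since every cell is matched, this defines a homomorphism $\pi_1(Y)\to F(x,y)$. It sends the two noise loops at $\eps$ to a basis. So these loops freely generate a subgroup of $\pi_1(Y)$, and by Corollary~\ref{cor:lift}(1) that subgroup maps isomorphically onto $H$.
\end{proof}

\section{The lower bound}\label{sec:lower}

For $u\in\Sigma^*$, define $g_u=(u\e)\,\theta_*\,(u\e)^{-1}$. This is a Dehn-reduced word of length $2|u|+3$.

\begin{prop}\label{prop:lower}
We have $g_u\in H$ if and only if $u$ is derivable. In that case $\cost(u)\le\lceil\log|g_u|_H\rceil$. Consequently $\Dist_H^G(2n+3)\ge2^{f(n)-1}$ for all $n\ge1$.
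\end{prop}

\begin{proof}
If $u$ is derivable, then $g_u$ labels a closed path at $\eps$ in $Y$. Every such path represents an element of $H$, by Lemma~\ref{lem:edges} below, whose proof does not use this section.

Conversely, suppose $g_u\in H$ and let $m=\lceil\log|g_u|_H\rceil$. By Corollary~\ref{cor:lift}(2), $g_u$ labels a closed path at $\eps$ in $Y_m$. As $Y_m$ is folded, the $\theta_*$-edge at $u\e$ must be a loop. So $(u\e,\theta_*)$ is $m$-true, and $u$ has a derivation of width at most $m$. By normality, $\cost(u)\le m$. For the last claim, take $u$ with $|u|\le n$ and $\cost(u)=f(n)$.
\end{proof}

\section{The upper bound}\label{sec:upper}

For an edge $e$ of $Y$, let $h(e)\in G$ be read along the closed path that runs in $T$ from $\eps$ to $e$, crosses $e$, and returns in $T$. Put $\|e\|=|h(e)|_H$ if $h(e)\in H$, and $\|e\|=\infty$ otherwise. Edges of $T$ have $\|e\|=0$. We will repeatedly use the following observation.
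\begin{itemize}
\item[($*$)] If a $2$-cell crosses $e$ exactly once, then $\|e\|$ is at most the sum of $\|e'\|$ over the other edges $e'$ that it crosses, counted with multiplicity.
\end{itemize}
Give the vertices $c$ and $z(c,\theta)$ \emph{level} $|c|$. Give the interior vertices of a path (E5) or (E6) the level of its initial vertex. The ends of an edge then differ in level by at most $1$. The level of an edge is that of its initial vertex.

\begin{lemma}\label{lem:edges}
There is a constant $C$ such that $\|e\|\le C^{f(\ell)+1}$ for every edge $e$ of level $\ell$. In particular, every closed path at $\eps$ in $Y$ represents an element of $H$.
\end{lemma}

\begin{proof}
Let $L$ be the length of the longest relator. We treat the edges outside $T$ in turn.

\emph{Noise loops.} By ($*$) for the (R1)-cells and induction, a noise loop at $c$ has $\|e\|\le L^{|c|}$. So the Rips word on any cell at $c$ contributes at most $L^{|c|+1}$ to the sum in ($*$).

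\emph{Edges (E3).} By ($*$) for the (R2)-cells and induction, such an edge of level $\ell$ has $\|e\|\le L+L^2+\dots+L^\ell\le2L^\ell$. So, on an (R3)-cell at $c$, the Rips word and the edges (E3) together contribute at most $5L^{|c|+1}$.

\emph{Last edges of paths (E5).} By ($*$) for the corresponding (R3)-cell, such an edge of level $\ell$ has $\|e\|\le5L^{\ell+1}$.

\emph{True loops.} Write $\|c,\theta\|$ for the value on the true loop of $(c,\theta)$. For a step $(c,\theta)\to(c',\theta')$ between true configurations, ($*$) shows that each of $\|c,\theta\|$ and $\|c',\theta'\|$ exceeds the other by at most $5L^{|c|+1}$. The run from a true configuration $(c,\theta)$ to its end $(u\e,\theta_*)$ never repeats a configuration and never increases length. So it has at most $|\Theta|(|A|+1)^{|c|}$ steps. With $K=5L|\Theta|(|A|+1)$, we get
\begin{equation}\label{eq:run}
\|c,\theta\|\le\|u\e,\theta_*\|+K^{|c|+1},\qquad \|u\e,\theta_*\|\le\|c,\theta\|+K^{|c|+1}.
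\end{equation}

Fix $m$ and put $B=K^{3m+4}$. We claim that $\|u\e,\theta_*\|\le10^kB$ whenever $u$ has a derivation of height at most $k$ and width at most $m$. For $u=\eps$, the (R4)-cell gives $\|\e,\theta_*\|\le L^2\le B$. Otherwise let $u\Leftarrow v,w$ be the rule at the root, and let $c=u\#v\#w\e$. Then $|c|\le3m+3$. By induction on $k$, Lemma~\ref{lem:automaton} and \eqref{eq:run}, both $\|c,\theta_1\|$ and $\|c,\theta_2\|$ are at most $10^{k-1}B+B$. The (R5)-cell at $c$ gives $\|c,\theta_0\|\le4(10^{k-1}B+B)+B$. By \eqref{eq:run} again,
$$\|u\e,\theta_*\| \ \le \ 4\cdot10^{k-1}B+6B \ \le \ 10^kB,$$
which proves the claim.

The run from a true configuration $(c,\theta)$ with $|c|=\ell$ ends at some $(u\e,\theta_*)$ with $|u|\le\ell$, and so $\cost(u)\le f(\ell)$. Hence
$$\|c,\theta\| \ \le \ 10^{f(\ell)}K^{3f(\ell)+4}+K^{\ell+1}.$$

\emph{Last edges of paths (E6).} The (R5)-cell at $c$ crosses such an edge once. Apart from that edge, its Rips word, and edges of $T$, it makes at most three crossings, all of true loops at $c$. So ($*$) bounds this edge by $L^{|c|+1}$ plus three times the preceding bound.

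As $\ell\le f(\ell)$, each of these bounds is at most $C^{f(\ell)+1}$ for a suitable $C$.
\end{proof}

\begin{prop}\label{prop:upper}
$\Dist_H^G(n)\le n\,C^{f(n)+1}$ for all $n$.
\end{prop}

\begin{proof}
Let $h\in H$ with $|h|_G\le n$. By Corollary~\ref{cor:lift}(2), a geodesic word for $h$ labels a closed path at $\eps$ in $Y$. That path has at most $n$ edges $e$, all of level at most $n$, and $h$ is the product of the corresponding elements $h(e)^{\pm1}$. Apply Lemma~\ref{lem:edges}.
\end{proof}

Lemma~\ref{lem:normal} and Propositions~\ref{prop:free}, \ref{prop:lower} and~\ref{prop:upper} combine to give the following.

\begin{thm}\label{thm:realize}
For every derivation system $\D$ there are a group $G$ with a finite $C'(1/6)$ presentation and a $2$-generator subgroup $H$ such that $2^n\preceq\Dist_H^G$ and $\log\Dist_H^G\simeq f_\D$. A word $u$ is derivable if and only if $g_u\in H$. If $\D$ is unambiguous, then $H$ is free of rank $2$.
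\end{thm}

\section{The converse}\label{sec:converse}

In this section $H$ is any finitely generated subgroup of a hyperbolic group $G$. Choose finite symmetric generating sets $X$ for $H$ and $Z\supseteq X$ for $G$. Let $d$ be the metric on the Cayley graph of $G$, and let $\delta$ be a hyperbolicity constant for it.

\subsection{Cutting a path along short chords}

We use \cite[Proposition~III.H.1.6]{BH}: if a path of length $L\ge1$ has the same endpoints as a geodesic, then it comes within $\delta\log L+1$ of every point of that geodesic.

\begin{lemma}\label{lem:chords}
Let $h\in H$ with $|h|_H=L\ge1$, and let $m\ge\max\{|h|_G,\,2\delta\log L+5\}$. Then there is a rooted ordered binary tree with $L$ leaves, whose vertices $p$ carry labels $g_p\in H$ with $|g_p|_G\le m$, such that the root is labelled $h$, the leaves are labelled by elements of $X$, and every other label is the product of the labels of its two children.
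\end{lemma}

\begin{proof}
Let $1=h_0,h_1,\dots,h_L=h$ be the prefixes of a shortest word on $X$ for $h$. The labels will be elements $h_i^{-1}h_j$. It is enough to show that if $j-i\ge2$ and $D=d(h_i,h_j)\le m$, then there is $k$ with $i<k<j$ such that $d(h_i,h_k)$ and $d(h_k,h_j)$ are at most $m$.

Put $r=\delta\log L+2$. If $D\le2r$, take $k=i+1$. Otherwise, the midpoint of a geodesic from $h_i$ to $h_j$ is within $r$ of some $h_k$ with $i\le k\le j$. As $r<D/2$, we have $k\ne i,j$, and both distances are at most $D/2+r<D$.
\end{proof}

\subsection{Balancing}

The tree of Lemma~\ref{lem:chords} may be tall. We rebalance it by the method of Brent \cite{Brent} and Ruzzo \cite{Ruzzo}. Fix $m\geq 1$. On the ball of radius $m$ about $1$ in $G$, define relations $\lto_k$ as follows.
\begin{itemize}
\item $g\lto_0g'$ if $g=g'$, or if $g\in X$ and $g'=1$.
\item $g\lto_{k+1}g'$ if $g\lto_kg''\lto_kg'$ for some $g''$ in the ball.
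\item $g\lto_{k+1}g'$ if $g\in\{g''g',g'g''\}$ for some $g''$ in the ball with $g''\lto_k1$.
\end{itemize}
These relations are reflexive, so they increase with $k$. By induction on $k$,
\begin{equation}\label{eq:sound}
g\lto_kg' \ \implies \ g=h_1g'h_2 \text{ for some } h_1,h_2\in H \text{ with } |h_1|_H+|h_2|_H\le2^k.
\end{equation}

\begin{lemma}\label{lem:balance}
For $h$, $L$ and $m$ as in Lemma~\ref{lem:chords}, we have $h\lto_k1$ with $k=4\lceil\log L\rceil$.
\end{lemma}

\begin{proof}
Let $|p|$ be the number of leaves at or below a vertex $p$ of the tree. We prove the following for all $j\ge0$.
\begin{itemize}
\item[(a$_j$)] If $|p|\le2^j$, then $g_p\lto_{4j}1$.
\item[(b$_j$)] If $p'$ is at or below $p$ and $|p|-|p'|\le2^j$, then $g_p\lto_{4j+3}g_{p'}$.
\end{itemize}
Statement (a$_0$) is immediate.

Assume (a$_j$), and also (b$_{j-1}$) if $j\geq 1$. For (b$_j$) we may suppose $p\ne p'$. Let $q$ be the last vertex on the path from $p$ to $p'$ with $|p|-|q|\le(|p|-|p'|)/2$. Let $q'$ be the next vertex on the path, and let $q''$ be its sibling. Both $|p|-|q|$ and $|q'|-|p'|$ are at most $2^{j-1}$. So $g_p\lto_{4j+1}g_q$ and $g_{q'}\lto_{4j+1}g_{p'}$, by (b$_{j-1}$) or, when $j=0$, because $p=q$ and $q'=p'$. Also $|q''|\le2^j$, so (a$_j$) gives $g_q\lto_{4j+1}g_{q'}$. Composing twice gives (b$_j$).

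Now assume (a$_j$) and (b$_j$), and suppose $2^j<|p|\le2^{j+1}$. Choose $p'$ at or below $p$, as low as possible with $|p'|>2^j$. Applying (a$_j$) to both children of $p'$ gives $g_{p'}\lto_{4j+2}1$. By (b$_j$), $g_p\lto_{4j+3}g_{p'}$. So $g_p\lto_{4j+4}1$, which proves (a$_{j+1}$).
\end{proof}

\begin{thm}\label{thm:converse}
There is a derivation system $\D$ with $f_\D\simeq\log\Dist_H^G$.
\end{thm}

\begin{proof}
Take new letters $\#,\square,\dia$. For $m\ge1$, $0\le k\le m$ and words $\omega,\omega'\in Z^*$ of length at most $m$, put
$$[\omega,\omega',k,m] \ = \ \omega\#\omega'\#\square^k\dia^m.$$
This word has length between $m$ and $4m+2$. The rules are the following, whenever the brackets in them are defined.
\begin{itemize}
\item $[\omega,\omega',0,m]\Leftarrow\eps,\eps$, if $\omega\lto_0\omega'$.
\item $[\omega,\omega',k+1,m]\Leftarrow[\omega,\omega'',k,m],\,[\omega'',\omega',k,m]$.
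\item $[\omega,\omega',k+1,m]\Leftarrow[\omega'',\eps,k,m],\,\eps$, if $\omega$ equals $\omega''\omega'$ or $\omega'\omega''$ in $G$.
\item $\omega\#\Leftarrow[\omega,\eps,m,m],\,\eps$.
\end{itemize}
They can be recognized in linear space, because Dehn's algorithm solves the word problem in $G$ \cite[Theorem~III.$\Gamma$.2.6]{BH}.

The word $[\omega,\omega',k,m]$ is derivable exactly when $\omega\lto_k\omega'$ in the ball of radius $m$. Its cost is then at most $4m+2$, and so is at most linear in its length. By \eqref{eq:sound}, if $\omega\#$ is derivable, then $\omega$ represents some $h\in H$ and $\log|h|_H\le\cost(\omega\#)$. Conversely, suppose $\omega$ represents $h\in H$. By Lemma~\ref{lem:balance}, or by reflexivity if $h=1$, the word $\omega\#$ is derivable with cost $O(|\omega|+\log|h|_H+1)$. Hence
$$\log\Dist_H^G(n)\le f_\D(n+1), \qquad f_\D(n)=O\big(n+\log\Dist_H^G(n)+1\big). \qedhere$$
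\end{proof}

\section{Leveraging our groups}\label{sec:leverage}

\subsection{Prescribing the subgroup}

To replace a free subgroup by a given hyperbolic group, we amalgamate, following Kapovich \cite{Kap1} and Dani and Riley \cite[Section~6.2]{DR1}. We need three facts.
\begin{itemize}
\item[(F1)] A non-elementary hyperbolic group is hyperbolic relative to a subgroup $F_2\times E$, where $F_2$ is free of rank $2$ and $E$ is finite. This is \cite[Theorem~6.14]{DGO} in the form given in \cite[Appendix~B]{MOY}.
\item[(F2)] If $H$ is hyperbolic relative to $P$, and $P$ embeds in a finitely generated group $K$, then $H*_PK$ is hyperbolic relative to $K$ \cite[Theorem~0.1(2)]{Dah}.
\item[(F3)] If a finitely generated group is hyperbolic relative to $K$, then $K$ is undistorted in it. If $K$ is hyperbolic, then so is the whole group \cite[Lemma~5.4 and Corollary~2.41]{Osin}.
\end{itemize}

\begin{prop}\label{prop:amalgam}
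Let $H_0$ be a rank-$2$ free subgroup of a hyperbolic group $G_0$, and let $H$ be a non-elementary hyperbolic group. Then there is a hyperbolic group $G$ containing $G_0$ and $H$ such that
$$H\cap G_0=H_0,\qquad \Dist_{H_0}^{G_0}\preceq\Dist_H^G,\qquad \log\Dist_H^G\simeq\log\Dist_{H_0}^{G_0}.$$
\end{prop}

\begin{proof}
Take $P\cong F_2\times E$ in $H$ as in (F1), and identify it with the subgroup $H_0\times E$ of the hyperbolic group $K=G_0\times E$. Then $\Dist_P^K\simeq\Dist_{H_0}^{G_0}$. Let $G=H*_PK$. Since $H\cap K=P$, we have $H\cap G_0=H_0$. By (F2) and (F3), $G$ is hyperbolic, $K$ is undistorted in $G$, and $P$ is undistorted in $H$. The last of these gives $\Dist_P^K\preceq\Dist_H^G$.

For the upper bound, let $\omega$ be a word of length $n$ on the generators of $H$ and $K$ that represents an element of $H$. Let $g_0,\dots,g_n$ be its prefixes. In the Bass--Serre tree, consecutive edges $g_iP$ and $g_{i+1}P$ share a vertex, and $g_i\in H$ exactly when $g_iP$ is incident with the vertex $H$. Suppose $g_i\in H$ and $g_{i+1}\notin H$, and let $j>i$ be least with $g_j\in H$. The edge $g_iP$ separates the edges $g_{i+1}P,\dots,g_{j-1}P$ from the vertex $H$. So $g_jP=g_iP$.

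Thus $\omega$ is a concatenation of at most $n$ subwords, each of which is a generator of $H$ or represents an element of $P$. As $K$ is undistorted in $G$, there is $C$ with
$$\Dist_H^G(n) \ \le \ n+Cn\,\Dist_P^K(Cn).$$
Taking logarithms completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Theorem~\ref{thm:converse} shows that (1) implies (2). Theorem~\ref{thm:realize} shows that (2) implies (1) and, with Lemma~\ref{lem:exp}, that (2) implies (3) for tame $f$. Taking logarithms shows that (3) implies (1). The last sentence follows from Theorem~\ref{thm:realize}, Proposition~\ref{prop:amalgam} and Lemma~\ref{lem:exp}.
\end{proof}

\subsection{Space functions}

Part (2) of the next lemma is Savitch's argument \cite{Sav}.

\begin{lemma}\label{lem:space}
\begin{enumerate}
\item For every deterministic machine $M$ there is an unambiguous system $\D$ with $f_\D\simeq S_M$, such that $M$ accepts $w$ if and only if $w\dia$ is derivable.
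\item For every system $\D$, one can decide in space $O(m^2)$ whether a word of length at most $m$ has a derivation of cost at most $m$. There is a deterministic machine $M$ with $f_\D\preceq S_M\preceq f_\D^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), add letters $\square$ and $\dia$ to the input alphabet. For inputs $w$ and $m\ge1$, take the rules
\begin{itemize}
\item $w\square^m\Leftarrow\eps,\eps$, if $M$ accepts $w$ after visiting exactly $m$ cells;
\item $w\dia\Leftarrow w\square^m,\eps$.
\end{itemize}
Rules of the first kind can be recognized in linear space by simulating $M$, with a counter to detect cycling. The system is unambiguous. If $M$ accepts $w$ after visiting $m$ cells, then $w\square^m$ has cost $|w|+m$ and $w\dia$ has cost $\max\{2,|w|+m\}$. So $f_\D\simeq S_M$.

For (2), test recursively whether $u$ has a derivation of height at most $k$ and width at most $m$, by running through all pairs $v,w$ of length at most $m$. The recursion has depth at most $m$, and each level takes space $O(m)$. Let $M$, on input $u$, try $m=|u|,|u|+1,\dots$ in turn. It marks $m$ cells for each attempt, and accepts at the first success. It accepts exactly the derivable words, using space between $\cost(u)$ and $O(\cost(u)^2+1)$.
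\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Theorem~\ref{thm:realize} to the system from Lemma~\ref{lem:space}(1). With Lemma~\ref{lem:exp}, this settles the case where $H$ is free of rank $2$. Proposition~\ref{prop:amalgam} and Lemma~\ref{lem:exp} give the general case.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Theorem~\ref{thm:A} shows that (3) implies (2), and (2) trivially implies (1). Given (1), Theorem~\ref{thm:B} provides $\D$ with $f_\D\simeq f$. Lemma~\ref{lem:space}(2) then provides $M$ with $f\preceq S_M\preceq f^2\preceq f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Make the construction of Theorem~\ref{thm:A} with a machine $M$ that accepts a non-recursive set. By Lemma~\ref{lem:space}(1), Theorem~\ref{thm:realize} and Proposition~\ref{prop:amalgam}, $M$ accepts $w$ if and only if $g_{w\dia}\in H$. So membership in $H$ is undecidable. The word problem in $G$ is decidable, so a recursive bound on $\Dist_H^G$ would decide membership by a finite search.
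\end{proof}

\begin{remark}\label{rem:time}
\emph{Let $T(n)\ge n$ be the time function of a non-deterministic machine. That is, $T(n)$ is the maximum, over accepted inputs of length at most $n$, of the length of a shortest accepting computation. For $t=1,2,\dots$, a deterministic machine can try all computations of length $t$ on input $w$ in space $O(t+|w|)$. If it marks $t^3$ cells and accepts at its first success, then its space function is $\simeq T^3$.}
\end{remark}

\subsection{Which exponents occur}

The proof below follows Olshanskii's argument in \cite{Ol}. Let $\log^k$ and $\tow^k$ be the $k$-fold iterates of $\log$ and of $t\mapsto2^t$. Zero-fold iterates are the identity.

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The function $F(n)=\exp^{k-1}(n^\alpha)$ is tame, and $\log^kF(n)=\alpha\log n+O(1)$. It follows that, for a function $g$ with $g(n)\ge n$,
\begin{equation}\label{eq:alpha}
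g\simeq F \iff \log^kg(n)=\alpha\log n+O(1).
\end{equation}
Rounding each logarithm down to an integer changes $\log^k g(n)$ by $O(1)$.

Assume (3). On inputs of large length $n$, let a machine compute the approximation $\alpha_j$ for an integer $j$ with $(\ln n)/(2C)\le j\le(\ln n)/C$. This takes space $O(\exp^{k-1}(n))$, which is $O(F(n))$. The machine then computes
$$l \ = \ \big\lfloor\alpha_j\lfloor\log n\rfloor\big\rfloor \ = \ \alpha\log n+O(1),$$
marks $\tow^k(l)$ cells, and accepts. By \eqref{eq:alpha}, its space function is $\simeq F$. So Theorem~\ref{thm:A} gives (2), and (2) trivially implies (1).

Assume (1). By Theorem~\ref{thm:B} there is a system $\D$ with $f_\D\simeq F$. Fix an integer $\beta>\alpha$ and put $m=\tow^{k-1}(n^\beta)$. By \eqref{eq:alpha}, $f_\D(n)\le m$ for all large $n$. So, by Lemma~\ref{lem:space}(2), we can compute $f_\D(n)$ in space $O(m^2)$ by testing every word of length at most $n$ at every cost up to $m$. By \eqref{eq:alpha}, taking $k$ rounded logarithms of $f_\D(n)$ and dividing by $\log n$ gives $\alpha+O(1/\log n)$. Take $n=2^{C'j}$ for a large integer constant $C'$. Then the error is at most $1/j$, and the space used is at most $\exp^k(Cj)$ for some $C$. This is (3).
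\end{proof}

\end{document}
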